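\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Relaxation of black holes with scalar fields]{Relaxation of spherically symmetric black holes with massive or charged scalar fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study spherically symmetric black holes for the Einstein--Maxwell--Klein--Gordon system, with data of any size. For a massive neutral field, we prove that the exterior of every uncharged black hole converges to Schwarzschild on bounded ranges of the area radius, and that of every subextremal charged black hole to Reissner--Nordstr\"om. For a massless field of arbitrary charge, we prove convergence to a subextremal Reissner--Nordstr\"om solution unless a sequence of spheres becomes extremal. The proof adapts the compactness/rigidity and channel of energy method of Duyckaerts, Kenig and Merle, with the event horizon as the channel.
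\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the Einstein--Maxwell--Klein--Gordon system in spherical symmetry. The unknowns are a metric $g=-\Omega^2du\,dv+r^2g_{S^2}$, a potential $A=A_udu+A_vdv$, a charge function $Q$, and a complex scalar field $\phi$ of mass $\mu\geq 0$ and charge $e\in\RR$. Let $D=d+ieA$ and
$$k=1-\frac{Q^2}{r^2}-\mu^2r^2|\phi|^2.$$
Subscripts $u,v$ denote derivatives, except on $A$ and $D$. The equations are
\begin{gather}
\label{Er}
(r^2)_{uv}=-\tfrac12\Omega^2k,\\
\label{EO}
(\log\Omega^2)_{uv}=\frac{\Omega^2}{2r^2}+\frac{2r_ur_v}{r^2}-\frac{\Omega^2Q^2}{r^4}-2\re\big(D_u\phi\,\overline{D_v\phi}\big),\\
\label{Ray}
(\Omega^{-2}r_u)_u=-r\Omega^{-2}|D_u\phi|^2,\qquad (\Omega^{-2}r_v)_v=-r\Omega^{-2}|D_v\phi|^2,\\
\label{KG}
D_uD_v\phi+\frac{r_u}{r}D_v\phi+\frac{r_v}{r}D_u\phi=\frac{\Omega^2}{4}\Big(\frac{ieQ}{r^2}-\mu^2\Big)\phi,\\
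\label{Max}
\partial_uA_v-\partial_vA_u=\frac{\Omega^2Q}{2r^2},\quad Q_u=-er^2\im\big(\phi\overline{D_u\phi}\big),\quad Q_v=er^2\im\big(\phi\overline{D_v\phi}\big).
\end{gather}
The Hawking mass $m$ is defined by $f:=1-2m/r=-4\Omega^{-2}r_ur_v$.

By a \emph{black hole exterior} we mean a smooth solution on $\DDD=[u_0,0]\times[1,v_*)$, where $u_0<0$ and $1<v_*\leq\infty$, with $r,\Omega>0$ and
\begin{equation}
\label{BH}
r_u<0\text{ on }\DDD,\qquad \lim_{v\to v_*}r(u,v)=\infty\text{ for }u<0,\qquad \sup_v r(0,v)<\infty.
\end{equation}
The ray $\{u=0\}$ is the event horizon. By \eqref{Ray}, $r_v>0$ for $u<0$. Hence $r(0,v)$ is nondecreasing, and we denote its limit by $r_+$. If the development of asymptotically flat data without antitrapped spheres contains a trapped sphere, then its exterior is of this form near timelike infinity (see \cite{Da05,Ko13}). We will only use \eqref{BH}.

Our purpose is to determine the final state of such an exterior. For a massless neutral field this was done by Christodoulou \cite{Ch87} and by Dafermos and Rodnianski \cite{DaRo05}: the solution converges to Schwarzschild or, under a subextremality assumption, to Reissner--Nordstr\"om. The same is expected for massive and for charged fields \cite{Ko13}, and it is taken as a hypothesis, with a rate, in work on the black hole interior such as \cite{VdM18}. The results we know in this direction are linear or perturbative. Decay on a fixed background is proved in \cite{PSV23} for massive fields and in \cite{VdM22} for weakly charged fields; see also \cite{GMA26}. Stability under small spherically symmetric perturbations is proved in \cite{HoSm13} for Schwarzschild--anti-de Sitter with Klein--Gordon matter, and in \cite{Tr26} for Schwarzschild with massless Dirac matter. To our knowledge, the large data problem was open for both massive and charged fields.

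We take our strategy from the work of Duyckaerts, Kenig and Merle \cite{DKM14} on supercritical wave equations. They show that a solution which sends no energy through a channel is equal to a stationary solution, constructed by an ODE argument from the far end of that channel, and that this stationary solution lies outside the admissible class. Their channel is the exterior of a light cone. It is not suitable for a massive field, whose energy travels slower than light, and we use the event horizon instead. The flux through the horizon is finite because its area is bounded. We deduce that every late-time limit equals a stationary solution constructed from the horizon, on the whole interval of existence of that solution. This is a dynamical form of the stationarity of non-expanding horizons (compare \cite{FRW99}). The stationary solutions with $\phi\neq0$ are then excluded by arguments descending from the no-hair theorems of Bekenstein \cite{Be72} and Mayo and Bekenstein \cite{MaBe96}. Unlike in those theorems, we do not know in advance that the limit is asymptotically flat. For charged fields we also use the red-shift estimate of \cite{DaRo05} and the $r^p$ method of \cite{DaRo10}.

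We point out what is not proved here. We obtain no rate of convergence, and we do not describe the exterior in the extremal case, which does occur in gravitational collapse \cite{KeUn22}. If $e$ and $\mu$ are both nonzero, we only obtain convergence to stationary solutions along subsequences (Theorem \ref{T:rigidity}). Spherical symmetry is essential: there are rotating black holes with massive scalar hair \cite{ChSR17}.

Let $f_q(r)=\big(1-\frac{r_+}{r}\big)\big(1-\frac{q^2}{r_+r}\big)$. We say that the exterior \emph{settles down to Reissner--Nordstr\"om with charge $q$} if, for all $R>r_+$,
\begin{equation}
\label{settle}
\lim_{v\to v_*}\ \sup_{\{u\,:\,r(u,v)\leq R\}}\left(|\phi|+\Big|\frac{D_u\phi}{r_u}\Big|+|Q-q|+|f-f_q(r)|\right)=0.
\end{equation}
To interpret this, let $d\tilde v=\frac{\Omega^2}{2|r_u|}(0,v)\,dv$. Then $g=-b^2f\,d\tilde v^2+2b\,d\tilde v\,dr+r^2g_{S^2}$, where $b=1$ on the horizon and $\partial_r\log b=r|D_u\phi/r_u|^2$ by \eqref{Ray}. Thus \eqref{settle} gives uniform convergence of $g$ to the Reissner--Nordstr\"om metric in ingoing Eddington--Finkelstein coordinates, for $r\leq R$ and up to the horizon. The case $q=0$ is Schwarzschild.

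\begin{theo}
\label{T:massive}
Let $\mu>0$ and $e=0$, so that $Q$ is constant. In every black hole exterior the event horizon is future complete, $\phi\to0$ along it, and $|Q|\leq r_+$. If $|Q|<r_+$, the exterior settles down to Reissner--Nordstr\"om with charge $Q$. In particular, every black hole exterior for the Einstein--Klein--Gordon system ($Q=0$) settles down to Schwarzschild with mass $r_+/2$.
\end{theo}

\begin{theo}
\label{T:charged}
Let $\mu=0$ and $e\in\RR$. Consider a black hole exterior such that $m(u_0,v)$ is bounded and $\phi(u_0,v)\to0$ as $v\to v_*$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] The event horizon is future complete, and the exterior settles down to Reissner--Nordstr\"om with some charge $q$, $|q|<r_+$.
\item[(b)] There is a sequence $(u_n,v_n)\in\DDD$ with $v_n\to v_*$, along which $2m/r\to1$ and $\liminf|Q|/r\geq1$.
\end{enumerate}
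\end{theo}

The paper is organized as follows. In Section \ref{S:reduction} we deduce both theorems from a rigidity statement, Theorem \ref{T:rigidity}, and three propositions. Section \ref{S:rigidity} contains the proof of Theorem \ref{T:rigidity}. In Section \ref{S:hair} we show that the limits carry no scalar field, and in Section \ref{S:charge} that the charge converges.

\section{Reduction of the main theorems to a rigidity theorem}
\label{S:reduction}
We fix a black hole exterior. After changing the coordinate $v$ (and with it $v_*$) and the gauge, we may assume
$$\Omega(0,v)=1,\qquad A_u=0,\qquad A_v(0,v)=0.$$
Then $v$ is an affine parameter on the horizon, so that completeness means $v_*=\infty$. Let $a(u,v)=\int_1^vA_v(u,s)\,ds$ and
$$X=(r,\log\Omega^2,\phi,Q,a)\in\OOO:=(0,\infty)\times\RR\times\CC\times\RR^2.$$
We have $D_u\phi=\phi_u$, $D_v\phi=\phi_v+iea_v\phi$ and $a_{uv}=\Omega^2Q/(2r^2)$. Using \eqref{Er}, \eqref{EO}, \eqref{KG}, and differentiating the equation for $Q_u$ in $v$, we see that
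\begin{equation}
\label{sys}
X_{uv}=F(X)+B(X)[X_u,X_v],
\end{equation}
where $F$ and $B$ are smooth on $\OOO$ and $B(X)$ is real bilinear. This system is invariant under the boosts $(u,v)\mapsto(u/s,sv)$, $s>0$. We call \emph{stationary} its solutions of the form $Z(\xi)$, $\xi=-uv$. Each $X_*\in\OOO$ determines a unique maximal stationary solution $Z\in C^1([0,\xi_*),\OOO)$ with $Z(0)=X_*$ (see \S\ref{SSS:stat}).

\begin{theo}
\label{T:rigidity}
Let $e\in\RR$ and $\mu\geq0$. If $\mu=0$, assume that $\phi$ is bounded on the horizon. Then $v_*=\infty$, and $X(0,\cdot)$ takes its values in a compact subset of $\OOO$. Let $s_n\to\infty$ be such that
$$X(0,s_n)\to X_*=(r_+,0,\phi_*,Q_*,0),$$
let $Z$ be the stationary solution with $Z(0)=X_*$, and let $X^n(u,v)=X(u/s_n,s_nv)$. Then for all $U\in(0,\xi_*)$, the functions $X^n$, $X^n_u$ and $r^n_v$ converge uniformly on $[-U,0]\times[\frac12,1]$ to the corresponding functions for $Z(-uv)$.
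\end{theo}

A stationary solution obtained in this way will be called a \emph{limit profile}.

\begin{prop}
\label{P:A}
If $\mu>0$ and $e=0$, every limit profile satisfies $\phi_*=0$ and $|Q_*|\leq r_+$.
\end{prop}

If alternative (b) of Theorem \ref{T:charged} fails, there exist $\eps>0$ and $v_1<v_*$ such that
\begin{equation}
\label{NE}
v\geq v_1\text{ and }f(u,v)\leq\eps\ \Longrightarrow\ k(u,v)\geq2\eps.
\end{equation}

\begin{prop}
\label{P:B}
Under the assumptions of Theorem \ref{T:charged} and \eqref{NE}, $\phi$ is bounded on the horizon, and every limit profile satisfies $\phi_*=0$ and $|Q_*|<r_+$.
\end{prop}

\begin{prop}
\label{P:C}
Under the same assumptions, $Q(0,v)$ has a limit as $v\to\infty$.
\end{prop}

\begin{lemma}
\label{L:mod}
In the setting of Theorem \ref{T:rigidity}, assume that every limit profile satisfies $\phi_*=0$ and $|Q_*|<r_+$. Then \eqref{settle} holds with $q$ replaced by $Q(0,v)$.
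\end{lemma}
\begin{proof}
It suffices to prove the convergence along sequences $s_n$ as in Theorem \ref{T:rigidity}. By Lemma \ref{L:RN} below, the limit profile satisfies $\phi=0$, $Q=Q_*$, $f=f_{Q_*}(r)$, $r'>0$, and $r(\xi)\to\infty$ as $\xi\to\xi_*$. Choose $U<\xi_*$ with $r(U)>R$. For large $n$, the supremum in \eqref{settle} at $v=s_n$ only involves $u\in[-U/s_n,0]$. The quantities in \eqref{settle} are invariant under boosts, and $r^n_u(\cdot,1)$ is bounded away from $0$ on $[-U,0]$. The conclusion follows from Theorem \ref{T:rigidity} at $v=1$.
\end{proof}

Theorem \ref{T:massive} follows from Theorem \ref{T:rigidity}, Proposition \ref{P:A} and Lemma \ref{L:mod}. If (b) fails in Theorem \ref{T:charged}, then Theorem \ref{T:rigidity}, Propositions \ref{P:B} and \ref{P:C} and Lemma \ref{L:mod} give (a). Finally, assume (a), and consider a sequence with $v_n\to v_*$ and $f\to0$. Since $m$ is bounded from above (see \eqref{dm}), $r$ is bounded along this sequence. By \eqref{settle}, $r\to r_+$ and $|Q|/r\to|q|/r_+<1$. Thus (b) fails.

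\section{Rigidity at the event horizon}
\label{S:rigidity}
In this section we prove Theorem \ref{T:rigidity}, whose assumptions are in force throughout. We first bound the flux through the horizon (\S\ref{SSS:flux}), construct the stationary solutions (\S\ref{SSS:stat}), and control $X$ in a boost invariant neighborhood of the horizon (\S\ref{SSS:strip}). The comparison with a stationary solution is carried out in Subsection \ref{SS:proof}.

\subsection{Preliminaries}
\subsubsection{The flux through the horizon}
\label{SSS:flux}
Let $h(v)=|X_v(0,v)|$.
\begin{lemma}
\label{L:flux}
The function $X(0,\cdot)$ takes its values in a compact subset of $\OOO$, and
\begin{equation}
\label{flux}
H^2:=\int_1^{v_*}v\,h(v)^2\,dv<\infty.
\end{equation}
If $v_*=\infty$, then $vr_v(0,v)\to0$ as $v\to\infty$.
\end{lemma}
\begin{proof}
All functions are evaluated on $\{u=0\}$, where $\log\Omega^2=a=0$ and $r(1)\leq r\leq r_+$. By \eqref{Ray}, $r_{vv}=-r|\phi_v|^2$. Integrating by parts,
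$$\int_1^vs\,r|\phi_v|^2\,ds+vr_v(v)=r_v(1)+r(v)-r(1)\leq C.$$
Since $r_v\geq0$, we get $\int v|\phi_v|^2<\infty$ and $\int vr_v^2\leq C\int r_v<\infty$. If $v_*=\infty$, concavity gives $vr_v(v)\leq2(r(v)-r(v/2))\to0$.

We have $|Q_v|\leq C|\phi||\phi_v|$, so it remains to show that $\phi$ and $Q$ are bounded. If $v_*<\infty$, this holds because $\phi_v$ is integrable. Assume $v_*=\infty$. By \eqref{Er},
$$0<-(r^2)_u(v)=-(r^2)_u(1)+\frac12\int_1^vk\,ds,$$
so that $\int_1^v(Q^2+\mu^2|\phi|^2)\,ds\leq Cv$. Hence each interval $[v/2,v]$, $v\geq2$, contains a point where $Q^2+\mu^2|\phi|^2\leq C$. Moreover $\int_{v/2}^v|\phi_v|\leq C$ by Cauchy--Schwarz. This bounds $\phi$ if $\mu>0$, and $\phi$ is bounded by assumption if $\mu=0$. It follows that $\int_{v/2}^v|Q_v|\leq C$, and $Q$ is bounded too.
\end{proof}

\subsubsection{Stationary solutions}
\label{SSS:stat}
For $X=Z(-uv)$, equation \eqref{sys} becomes
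\begin{equation}
\label{ODE}
(\xi Z')'=-F(Z)+\xi B(Z)[Z',Z'].
\end{equation}
A $C^1$ function with $Z(0)=X_*$ solves \eqref{ODE} if and only if $Z'$ is a fixed point of the map
$$Z'\longmapsto\frac1\xi\int_0^\xi\big(-F(Z)+\zeta B(Z)[Z',Z']\big)\,d\zeta,\qquad Z=X_*+\int_0^\xi Z'.$$
On any fixed ball of $C([0,\xi_0])$ centered at the constant $-F(X_*)$, this map is within $O(\xi_0)$ of the center and has Lipschitz constant $O(\xi_0)$. It therefore has a unique fixed point if $\xi_0$ is small. For $\xi>0$, \eqref{ODE} is a regular ODE, and $Z$ extends to a maximal interval $[0,\xi_*)$. If $\xi_*<\infty$, then $(Z,Z')$ does not stay in a compact set of the phase space. The function $Z(-uv)$ is $C^1$ and has a continuous mixed derivative.

\subsubsection{Bounds near the horizon}
\label{SSS:strip}
\begin{lemma}
\label{L:strip}
There exist $\alpha,L>0$ such that $|X_u(u,v)|\leq Lv$ whenever $|u|v\leq\alpha$. Furthermore, $v_*=\infty$.
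\end{lemma}
\begin{proof}
By Lemma \ref{L:flux}, there exist $d,C_0>0$ such that $|F|$ and $|B|$ are defined and bounded by $C_0$ within distance $d$ of $X(\{u=0\})$. Let
$$L_0=\sup_u|X_u(u,1)|,\quad C_1=\exp\big(2C_0^2H^2+\tfrac12\big),\quad L=2C_1(L_0+2C_0).$$
Choose $\alpha\in(0,|u_0|)$ such that $L\alpha\leq d$, $C_0L\alpha\leq\frac12$ and $2C_0^2\alpha\leq\frac12$.

Assume that $|X_u|\leq Lv$ on a rectangle $[\bar u,0]\times[1,\bar v]$ with $|\bar u|\bar v\leq\alpha$. On this rectangle $|X(u,v)-X(0,v)|\leq d$, so that $|X_{uv}|\leq C_0+C_0|X_u||X_v|$. Gronwall's lemma in the variable $u$ gives
$$|X_v(u,v)|\leq2h(v)+2C_0|u|.$$
By \eqref{flux} and Cauchy--Schwarz, for $1\leq s\leq v$,
$$C_0\int_s^v|X_v|\leq2C_0H\sqrt{\log\frac vs}+\frac12\leq\frac12\log\frac vs+\log C_1.$$
Gronwall's lemma in the variable $v$ now gives
$$|X_u(u,v)|\leq C_1\Big(L_0\sqrt v+C_0\int_1^v\sqrt{v/s}\,ds\Big)\leq\frac L2v.$$
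The assumption holds for $\bar v=1$, and the first assertion follows by continuity in $\bar v$.

If $v_*$ were finite, we would have $r\leq r_++d$ on the whole ray $u=-\alpha/v_*$, contradicting \eqref{BH}.
\end{proof}

\subsection{Comparison with a stationary solution}
\label{SS:proof}
Let $s_n$, $Z$ and $U$ be as in Theorem \ref{T:rigidity}, and write $Z$ also for $Z(-uv)$. Let $\eta\in(0,\frac12)$ with $U\eta\leq\alpha$. For large $n$, $X^n$ solves \eqref{sys} on $[-U,0]\times[\eta,1]$. Set
$$W=X^n-Z,\qquad y_n(v)=\sup_{-U\leq u\leq0}\big(|W|+|W_u|\big)(u,v).$$
Below, $C$ depends on $U$ and $Z$, but not on $\eta$ or $n$.

\EMPH{Step 1: the data}
On $\{u=0\}$ we have $Z=X_*$, and thus $|W_v(0,v)|=h_n(v):=s_nh(s_nv)$. By \eqref{flux},
\begin{equation}
\label{hn}
\int_\eta^1h_n\,dv\leq|\log\eta|^{1/2}\Big(\int_{\eta s_n}^{s_n}vh^2\,dv\Big)^{1/2}\underset{n\to\infty}{\longrightarrow}0.
\end{equation}
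As $W(0,1)\to0$, we deduce $W(0,\eta)\to0$. On $\{v=\eta\}$, Lemma \ref{L:strip} gives $|X_u^n|\leq L\eta$, while $|Z_u|=\eta|Z'|\leq C\eta$. Hence
\begin{equation}
\label{yn}
\limsup_{n\to\infty}y_n(\eta)\leq C\eta.
\end{equation}

\EMPH{Step 2: propagation}
Fix $d'>0$ such that the closed $d'$-neighborhood of $Z([0,U])$ is contained in $\OOO$. As long as $y_n\leq d'$, the derivative $X^n_u$ is bounded. Writing
\begin{multline*}
W_{uv}=F(X^n)-F(Z)+B(X^n)[X^n_u,W_v]+B(X^n)[W_u,Z_v]\\
+\big(B(X^n)-B(Z)\big)[Z_u,Z_v],
\end{multline*}
we obtain $|W_{uv}|\leq C(y_n+|W_v|)$. Gronwall's lemma in $u$ gives $|W_v|\leq C(h_n+y_n)$, and therefore
$$y_n(v)\leq y_n(\eta)+C\int_\eta^v(h_n+y_n)\,ds.$$
By \eqref{hn}, \eqref{yn} and Gronwall's lemma, if $\eta$ is small and $n$ is large, then $y_n$ stays below $d'$ on $[\eta,1]$, and $\limsup_n\sup_{[\eta,1]}y_n\leq C\eta$. Since $\eta$ is arbitrary, $y_n\to0$ uniformly on $[\frac12,1]$.

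Finally, by \eqref{Er}, both $X^n$ and $Z$ satisfy
$$(rr_v)(u,v)=(rr_v)(0,v)+\frac14\int_u^0\Omega^2k\,du'.$$
The boundary term vanishes for $Z$, and it tends to $0$ uniformly for $X^n$ by Lemma \ref{L:flux}. This gives the convergence of $r^n_v$, and Theorem \ref{T:rigidity} is proved.\qed

\section{Exclusion of scalar hair}
\label{S:hair}
\subsection{Equations for the limit profiles}
Let $Z$ be a limit profile, with components $r,\log\Omega^2,\phi,Q,a$. The inequality $r_u\leq0$, the first equation in \eqref{Ray} (in integrated form) and the equation for $Q_u$ pass to the limit in Theorem \ref{T:rigidity}. Define
$$\sigma=\int_0^\xi\Omega^2\in[0,\sigma_*),\qquad P=4\xi\Omega^2,\qquad V=-2\xi a',\qquad\varphi=\exp(iea/2)\,\phi,$$
and denote $d/d\sigma$ by a dot. We have $\psi_{uv}=-\frac14\Omega^2(P\dot\psi)^{\cdot}$ for any function $\psi(\xi)$. Moreover $f=P\dot r^2$, $P\frac{d}{d\sigma}\log\Omega^2=\dot P-4$, and
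$$\exp(iea/2)D_u\phi=-v\Omega^2\Big(\dot\varphi+\frac{ieV}{P}\varphi\Big),\quad\exp(iea/2)D_v\phi=-u\Omega^2\Big(\dot\varphi-\frac{ieV}{P}\varphi\Big).$$
At $\sigma=0$ we have $P=V=0$ and $\dot P=4$. The equation for $a$ gives $\dot V=Q/r^2$, and \eqref{KG} becomes
\begin{equation}
\label{S1}
(r^2P\dot\varphi)^{\cdot}=r^2\Big(\mu^2-\frac{e^2V^2}{P}\Big)\varphi.
\end{equation}
Since $P\sim4\sigma$, a $C^1$ solution of this linear equation satisfies $|\dot\varphi(\sigma)|\leq C\sup_{[0,\sigma]}|\varphi|$ near $0$, and is thus determined by its value at $0$. After multiplication by a constant phase, we may therefore assume that $\varphi$ is real and $\varphi(0)=|\phi_*|$. The other equations give
\begin{gather}
\label{S2}
(Pr\dot r)^{\cdot}=k,\qquad\dot r\geq0,\\
\label{S3}
\ddot r=-r\Big(\dot\varphi^2+\frac{e^2V^2\varphi^2}{P^2}\Big),\\
\label{S4}
\dot V=\frac{Q}{r^2},\qquad\dot Q=\frac{e^2r^2V\varphi^2}{P},
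\end{gather}
and $\ddot P=2(f-1)r^{-2}+4Q^2r^{-4}-2P\dot\varphi^2+2e^2V^2\varphi^2/P$. Combining the last equation with \eqref{S2} and \eqref{S3},
\begin{equation}
\label{S5}
(r^2\dot P)^{\cdot}=\frac{2Q^2}{r^2}+2r^2\varphi^2\Big(\frac{2e^2V^2}{P}-\mu^2\Big).
\end{equation}
By \eqref{S2}, $k(0)=4r_+\dot r(0)\geq0$. In particular $|Q_*|\leq r_+$.

\begin{lemma}
\label{L:cont}
If $\sigma_*<\infty$, then $r,\dot r,\varphi,Q,V$ are bounded, $\dot\varphi\in L^2(0,\sigma_*)$, and $\liminf_{\sigma\to\sigma_*}P=0$.
\end{lemma}
\begin{proof}
By \eqref{S2} and \eqref{S3}, $0\leq\dot r\leq\dot r(0)$, and both $\dot\varphi$ and $eV\varphi/P$ belong to $L^2(0,\sigma_*)$. Hence $r$ and $\varphi$ are bounded, and so are $Q$ and $V$ by \eqref{S4}. Suppose that $P\geq c>0$ near $\sigma_*$. Then $\dot\varphi$ and $\dot P$ are bounded by \eqref{S1} and \eqref{S5}. Since $\dot\xi/\xi=4/P$, we have $\xi_*<\infty$, and $\Omega^2=P/(4\xi)$ lies between two positive constants near $\xi_*$. Thus $(Z,Z')$ stays in a compact set, contradicting the maximality of $\xi_*$.
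\end{proof}

\begin{lemma}
\label{L:RN}
If $\phi_*=0$ and $|Q_*|<r_+$, then $\varphi=0$, $Q=Q_*$, $f=f_{Q_*}(r)$, $\dot r$ is a positive constant, and $\sigma_*=\infty$.
\end{lemma}
\begin{proof}
We have $\varphi=0$ by uniqueness for \eqref{S1}. Hence $Q=Q_*$ and $\dot r=k(0)/(4r_+)>0$. By \eqref{S2}, $rf=\int_{r_+}^r(1-Q_*^2/\rho^2)\,d\rho=rf_{Q_*}(r)$. Then $P=f/\dot r^2$ stays away from $0$ when $\sigma$ does, and $\sigma_*=\infty$ by Lemma \ref{L:cont}.
\end{proof}

\subsection{Massive fields}
We prove Proposition \ref{P:A}. Let $\mu>0$, $e=0$, and assume $\varphi(0)>0$. By \eqref{S1}, $\varphi$ is increasing and
\begin{equation}
\label{grow}
r^2P\dot\varphi\geq c\sigma,\qquad c=\mu^2r_+^2\varphi(0)>0.
\end{equation}

\EMPH{Case 1: $\sigma_*<\infty$}
By Lemma \ref{L:cont} and \eqref{S5}, $\dot P$ is bounded, and thus $P\leq C(\sigma_*-\sigma)$. By \eqref{grow}, $\dot\varphi\geq c'/(\sigma_*-\sigma)$ near $\sigma_*$. This contradicts $\dot\varphi\in L^2$.

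\EMPH{Case 2: $\sigma_*=\infty$}
By \eqref{S2}, $\int_0^\sigma\mu^2r^2\varphi^2\leq\sigma$ for all $\sigma$. The integrand is nondecreasing, so $\mu r\varphi\leq1$. Consequently $r$ and $\varphi$ are bounded. By \eqref{S5}, $P\leq C(1+\sigma)^2$, and \eqref{grow} gives $\dot\varphi\geq c'/\sigma$ for $\sigma\geq1$. This contradicts the boundedness of $\varphi$, and the proposition is proved.\qed

\subsection{Pointwise bounds for massless fields}
In the rest of the paper we work under the assumptions of Proposition \ref{P:B}. In this subsection we return to the solution on $\DDD$, and we do not use Theorem \ref{T:rigidity}. By \eqref{Er} and \eqref{Ray},
\begin{equation}
\label{dm}
m_u=-\frac{2r^2r_v}{\Omega^2}|D_u\phi|^2+\frac{1-k}{2}r_u\leq0,\qquad m_v=-\frac{2r^2r_u}{\Omega^2}|D_v\phi|^2+\frac{1-k}{2}r_v\geq0.
\end{equation}
Hence $m(0,1)\leq m\leq\sup_vm(u_0,v)$. Fix $M\geq\max(r_+,r(u_0,1))$ such that $|m|\leq M$, and let $R_0=4M$. For $r\geq R_0$ we have $\frac12\leq f\leq\frac32$. On the outgoing rays $u<0$ we use $r$ as a parameter, and write $\partial_r=r_v^{-1}\partial_v$, $D_r=r_v^{-1}D_v$. Then
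\begin{equation}
\label{mr}
\partial_rm=\frac12r^2f|D_r\phi|^2+\frac{Q^2}{2r^2}.
\end{equation}

\begin{lemma}
\label{L:far}
There exists $C>0$ such that, on every outgoing ray $u<0$,
$$\int_{R_0}^\infty\Big(r^2|D_r\phi|^2+|\phi|^2+\frac{Q^2}{r^2}\Big)dr\leq C,\qquad\sup_{r\geq R_0}\Big(r|\phi|^2+\frac{Q^2}{r^{3/2}}\Big)\leq C.$$
\end{lemma}
\begin{proof}
The first and third terms of the integral are bounded by \eqref{mr}. If $r(u,v)\geq R_0$, then \eqref{dm} gives $\int_{u_0}^ur^2|D_u\phi|^2|r_u|^{-1}du'\leq C$. By Cauchy--Schwarz, $|\phi(u,v)|\leq|\phi(u_0,v)|+Cr^{-1/2}$. Thus $\phi\to0$ along every outgoing ray $u<0$, and $|\phi|\leq\int_r^\infty|D_r\phi|$. The bounds on $\phi$ follow from the inequalities of Cauchy--Schwarz and Hardy. Next, by \eqref{Max},
$$\Big|\partial_r\frac{Q^2}{r^{3/2}}\Big|\leq C\,\frac{|Q|}{r}\,r|D_r\phi|+C\,\frac{Q^2}{r^2},$$
and the right-hand side has bounded integral. Since $Q^2/r^2$ is integrable, $\liminf_{r\to\infty}Q^2r^{-3/2}=0$. The bound on $Q$ follows.
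\end{proof}

\begin{lemma}
\label{L:near}
The field $\phi$ is bounded on the horizon.
\end{lemma}
\begin{proof}
Increase $v_1$ in \eqref{NE} so that $r(u_0,v_1)>R_0$. We work in the region $\mathcal R=\{v\geq v_1,\ r\leq R_0\}$, where $r(0,1)\leq r\leq R_0$. The outgoing ray through a point of $\mathcal R$, followed to the past, stays in $\mathcal R$ until it reaches $\{v=v_1\}$. For $u<0$ we parametrize it by $\tau$, where
$$d\tau=\kappa\,dv,\qquad\kappa=\frac{\Omega^2}{4|r_u|},\qquad\text{so that}\quad dr=f\,d\tau.$$
Let $D_\tau=\kappa^{-1}D_v$, $\psi=rD_u\phi/r_u$, $z=\re(\bar\phi\psi)$ and $\omega=(k-f)/r$. By \eqref{Er}, \eqref{KG} and \eqref{Max},
\begin{equation}
\label{transport}
D_\tau\psi+\omega\psi=-D_\tau\phi+\frac{ieQ}{r}\phi,\qquad\partial_\tau z+\omega z=\re\big((\psi-\phi)\overline{D_\tau\phi}\big).
\end{equation}
Note that the Coulomb term has disappeared from the second equation.

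\EMPH{Step 1: damping}
By \eqref{dm}, $\int(|D_\tau\phi|^2+fQ^2)\,d\tau\leq C$ along the part of the ray in $\mathcal R$, and also $\int f\,d\tau\leq R_0$. Hence the set where $f>\eps$ has bounded $\tau$-measure, and the integrals of $Q^2$ and $|\omega|$ over this set are bounded. On its complement, \eqref{NE} gives $|Q|\leq R_0$ and $\omega\geq c:=\eps/R_0$. Therefore, uniformly with respect to the ray,
\begin{equation}
\label{damp}
\begin{gathered}
\exp\Big(-\int_{\tau'}^\tau\omega\Big)\leq C\exp\big(-c(\tau-\tau')\big)\quad\text{for }\tau'\leq\tau,\\
\int^\tau\exp\big(-c(\tau-\tau')\big)\big(|D_\tau\phi|+|Q|\big)\,d\tau'\leq C.
\end{gathered}
\end{equation}

\EMPH{Step 2: conclusion}
Let $K(v)=1+\sup_{\mathcal R\cap\{v'\leq v\}}|\phi|$, which is finite and nondecreasing. The functions $\psi$ and $z$ are bounded on $\{v=v_1\}$. By \eqref{damp}, the first equation in \eqref{transport} gives $|\psi|\leq CK$ on $\mathcal R$. The second one then gives $|z|\leq CK$. Now $z=\frac r2\,\partial_u|\phi|^2/r_u$. We integrate along ingoing rays, starting from $r=R_0$, where $|\phi|\leq C$ by Lemma \ref{L:far}. This yields $K^2\leq C+CK$, so $K$ is bounded.
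\end{proof}

\subsection{Massless fields}
We finish the proof of Proposition \ref{P:B}. By Lemma \ref{L:near}, Theorem \ref{T:rigidity} applies. Let $Z$ be a limit profile. It inherits the bound $|m|\leq M$, the pointwise bounds of Lemma \ref{L:far} for $r>R_0$, and the property that $k\geq2\eps$ wherever $f<\eps$. At $\sigma=0$, the last property gives $|Q_*|<r_+$. By \eqref{S5}, $P$ is increasing, so $\sigma_*=\infty$ by Lemma \ref{L:cont}.

The system \eqref{S1}--\eqref{S5} is invariant under $(Q,V)\mapsto(-Q,-V)$, and we may assume $Q_*\geq0$. If $Q_*>0$, \eqref{S4} shows that $Q$ and $V$ are positive and nondecreasing for $\sigma>0$. If $Q_*=0$, then $Q=V=0$, because $|V/P|\leq C\sup_{[0,\sigma]}|Q|$ near $0$.

\EMPH{Step 1: $r$ is unbounded}
Assume the contrary. By concavity, $\sigma\dot r\to0$. By \eqref{S2}, $Pr\dot r\leq\sigma$, so that $f\leq\sigma\dot r/r\to0$. Hence $k\geq2\eps$ for large $\sigma$. It follows that $Q$ is bounded, that $V\leq C\sigma$, and that $Pr\dot r\geq\eps\sigma$ for large $\sigma$. By \eqref{S4} and \eqref{S5},
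$$(r^2\dot P)^{\cdot}=2Q\dot V+4V\dot Q\leq4(VQ)^{\cdot},$$
and thus $P\leq C(1+\sigma)^2$. We obtain $\dot r\geq c/\sigma$ for large $\sigma$, a contradiction.

\EMPH{Step 2: the case $eQ_*=0$}
In this case $eV=0$, and $\varphi$ is constant by \eqref{S1}. Since $r\varphi^2$ is bounded for $r>R_0$, Step 1 gives $\varphi=0$.

\EMPH{Step 3: the case $eQ_*\neq0$}
We show that a nonzero $\varphi$ would have infinite energy. By Step 1 and concavity, $\dot r>0$. By \eqref{S2} and \eqref{S3},
$$\frac{dm}{dr}=\frac{r^2}{2}\Big(P\dot\varphi^2+\frac{e^2V^2\varphi^2}{P}\Big)+\frac{Q^2}{2r^2},\qquad0\leq-\frac{d}{dr}\log\dot r\leq\frac{2}{rf}\frac{dm}{dr}.$$
As $m$ is bounded and $f\to1$, both $\dot r$ and $P=f/\dot r^2$ have positive limits. Also $V\geq c>0$ for large $\sigma$. Let $\Phi=r\varphi$ and $G=(P\dot\Phi)^2+e^2V^2\Phi^2$. For large $\sigma$ we have $G\leq C\dot m$, so $G$ is integrable at infinity. On the other hand, \eqref{S1} and \eqref{S2} give
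$$(P\dot\Phi)^{\cdot}=\Big(\frac{k-f}{r^2}-\frac{e^2V^2}{P}\Big)\Phi.$$
Since $k-f=2m/r-Q^2/r^2$ is bounded, we get for large $\sigma$
$$\dot G=2\,\frac{k-f}{r^2}\,P\Phi\dot\Phi+2e^2V\dot V\Phi^2\geq-\frac{C}{r^2}\,G.$$
The function $r^{-2}$ is integrable in $\sigma$. Thus, if $G$ were positive at some large $\sigma$, it would stay above a positive constant, contradicting its integrability. Hence $G=0$ for large $\sigma$, and $\varphi=0$ by \eqref{S1}. This completes the proof of Proposition \ref{P:B}.\qed

\section{Convergence of the charge}
\label{S:charge}
We now prove Proposition \ref{P:C}. The horizon radius converges, so a change in $Q^2$ is a change in the mass of the black hole. We show that this mass cannot increase at late times, because very little energy comes back from large values of $r$.

We work in the region $\{u<0,\ r\geq R_0\}$. Replace $u$ by a function $t(u)$, with $t(u_0)=0$, such that $\gamma:=\Omega^2/(4r_v)$, computed in the coordinates $(t,v)$, equals $1$ on $\{r=R_0\}$. By \eqref{Ray}, $\partial_r\log\gamma=r|D_r\phi|^2$, so $1\leq\gamma\leq C$ by Lemma \ref{L:far}. On $\{r=R_0\}$ we have $dt=\kappa\,dv$. By \eqref{Ray} and Lemma \ref{L:strip}, $\kappa(u,v)\geq\kappa(0,v)\geq1/(4Lv)$. Hence $t$ ranges over $[0,\infty)$. From now on the coordinates are $(t,r)\in[0,\infty)\times[R_0,\infty)$, in which the ingoing null derivative is $\partial_t-\gamma f\partial_r$.

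\subsection{Energy estimates}
Let $Y=D_r(r\phi)$. For $R\geq2R_0$ and $T>0$, let
\begin{gather*}
\rho(t)=R+\tfrac14|t-T|,\qquad w(t,r)=\min\big(1,(r/\rho(t))^{3/2}\big),\\
J(t)=\int_{R_0}^{\rho(t)}\frac wr\Big(|Y|^2+\frac{Q^2}{r^2}\Big)dr.
\end{gather*}
Constants below are independent of $R$ and $T$.

\begin{lemma}
\label{L:rp}
For fixed $R$, $\displaystyle\limsup_{T\to\infty}\int_0^\infty J(t)\,dt\leq CR^{-1/2}$.
\end{lemma}
\begin{proof}
By \eqref{Er}, $\beta:=\partial_r(\gamma f)=\gamma(k-f)/r$. By Lemma \ref{L:far}, $|\beta|\leq Cr^{-3/2}$. Equation \eqref{KG} says that the ingoing covariant derivative of $Y$ equals $\beta(Y-\phi)+ie\gamma Q\phi/r$. Since $\partial_rQ=er\im(\phi\overline Y)$, we obtain
\begin{equation}
\label{identity}
\partial_t|Y|^2-\partial_r\big(\gamma f|Y|^2\big)+\frac{\gamma}{r^2}\partial_r(Q^2)=\beta\big(|Y|^2-2\re(\phi\overline Y)\big).
\end{equation}
We multiply \eqref{identity} by $w$ and integrate by parts on $[0,t']\times[R_0,r_j]$. By Lemma \ref{L:far}, $|Y|^2+Q^2/r^2$ is integrable on $[0,t']\times[R_0,\infty)$, so we can choose $r_j\to\infty$ such that the boundary terms at $r_j$ tend to $0$. The boundary terms containing $|Y|^2$ at $t=t'$ and at $r=R_0$ have a good sign. We are left with
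\begin{multline*}
\int_0^{t'}\!\!\int_{R_0}^\infty\Big((\gamma f\partial_rw-\partial_tw)|Y|^2-\gamma Q^2\partial_r\frac{w}{r^2}\Big)dr\,dt\leq\int_{R_0}^\infty(w|Y|^2)(0,r)\,dr\\
+\int_0^{t'}\frac{wQ^2}{r^2}(t,R_0)\,dt+\int_0^{t'}\!\!\int_{R_0}^\infty w\Big(\frac{Q^2}{r^2}\partial_r\gamma+2|\beta|\big(|Y|^2+|\phi|^2\big)\Big)dr\,dt.
\end{multline*}
We have $-\partial_r(w/r^2)\geq w/(2r^3)$. The function $\gamma f\partial_rw-\partial_tw$ vanishes for $r>\rho$, and for $r<\rho$ it equals
$$\frac32w\Big(\frac{\gamma f}{r}+\frac{\rho'}{\rho}\Big)\geq\frac{3w}{8r}.$$
The left-hand side therefore controls $\int_0^{t'}J$. The first term on the right-hand side tends to $0$ as $T\to\infty$, by dominated convergence. By Lemma \ref{L:far}, $Q^2r^{-2}\partial_r\gamma\leq Cr^{-3/2}\,r^2|D_r\phi|^2$. Since $wr^{-3/2}\leq\rho^{-3/2}$, the same lemma bounds the other two terms by $C\int_0^\infty\rho^{-3/2}dt\leq CR^{-1/2}$.
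\end{proof}

\subsection{End of the proof}
For $t\geq T$, let $\mathcal M(t)=2\int_{1/2}^1m(t,\theta\rho(t))\,d\theta$. By \eqref{dm}, $\partial_tm\leq\gamma f\partial_rm$. Using \eqref{mr} and $rD_r\phi=Y-\phi$,
$$\mathcal M'(t)\leq\frac C\rho\int_{\rho/2}^\rho\Big(|Y|^2+|\phi|^2+\frac{Q^2}{r^2}\Big)dr.$$
For $\rho/2\leq r\leq\rho$, Cauchy--Schwarz gives
$$r|\phi|\leq C+\int_{R_0}^\rho|Y|\,dr\leq C+J^{1/2}\Big(\int_0^\rho\frac rw\,dr\Big)^{1/2}\leq C+C\rho J^{1/2}.$$
Hence $\mathcal M'\leq C(J+\rho^{-2})$. Since $m$ is nondecreasing in $r$,
$$m\big(t,\rho(t)/2\big)\leq\mathcal M(t)\leq m(T,R)+C\int_0^\infty J\,dt+\frac CR,\qquad t\geq T.$$
We let $t\to\infty$, and then $T\to\infty$. By Lemma \ref{L:rp}, for all $R,R'\geq2R_0$,
\begin{equation}
\label{noreturn}
\limsup_{t\to\infty}m(t,R')\leq\liminf_{T\to\infty}m(T,R)+CR^{-1/2}.
\end{equation}
By Proposition \ref{P:B} and Lemma \ref{L:mod}, on each curve $\{r=R\}$,
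$$m=\frac{r_+}{2}+\frac{Q(0,v)^2}{2}\Big(\frac1{r_+}-\frac1R\Big)+o(1)\quad\text{as }v\to\infty.$$
We insert this in \eqref{noreturn} and let $R,R'\to\infty$. This gives $\limsup Q(0,v)^2\leq\liminf Q(0,v)^2$. Thus $Q(0,v)^2$ converges, and by continuity so does $Q(0,v)$. Proposition \ref{P:C} is proved.\qed

\end{document}
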